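\documentclass[10pt]{article}
\usepackage{fullpage,bm,amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\poly}{poly}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\tran}{\mathsf{T}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\fro}[1]{\left\|#1\right\|_{\mathsf F}}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\def\va{\bm a}\def\vb{\bm b}\def\ve{\bm e}\def\vf{\bm f}\def\vg{\bm g}
\def\vq{\bm q}\def\vv{\bm v}\def\vz{\bm z}
\def\mB{\bm B}\def\mF{\bm F}\def\mG{\bm G}\def\mI{\bm I}\def\mM{\bm M}
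\def\mN{\bm N}\def\mO{\bm O}\def\mR{\bm R}\def\mX{\bm X}\def\mY{\bm Y}\def\mZ{\bm Z}
\def\bL{\bm\Lambda}\def\bD{\bm\Delta}\def\bxi{\bm\xi}\def\bze{\bm\zeta}
\def\bphi{\bm\varphi}\def\bal{\bm\alpha}
\def\hB{\widehat{\bm B}}\def\hX{\widehat{\bm X}}\def\hY{\widehat{\bm Y}}
\def\hp{\widehat{\bm p}}\def\hq{\widehat{\bm q}}\def\hz{\widehat{\bm z}}
\def\hxi{\widehat{\bm\xi}}\def\hze{\widehat{\bm\zeta}}

\begin{document}
\title{Learning Observable Hidden Markov Models in Polynomial Time\\
via Pathwise Projection of Hankel Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The law of a hidden Markov model is encoded by low rank Hankel matrices that pair histories with futures. Spectral methods learn it in polynomial time if both factors of these matrices are well conditioned. Under observability, which concerns the future factor alone, the best algorithm known to us takes quasipolynomial time. We give a polynomial-time algorithm for this case. From independent output sequences of any $m$-step $\gamma$-observable model on $n$ symbols, it learns the law of $T$ outputs to total variation error $\varepsilon$ in time $\poly(n^m,T,1/\gamma,1/\varepsilon)$. No further condition is placed on the transitions or on the initial distribution, and no queries are used. The algorithm keeps the history factor incoherent by a least squares projection along the whole history, and it learns the incoherence constraint from the residuals of that projection.
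\end{abstract}

\section{Introduction}
Learning a hidden Markov model (HMM) is the task of estimating the law of a sequence whose symbols are emitted by an unobserved Markov chain. It is a basic problem in speech recognition \cite{rabiner}, biological sequence analysis \cite{durbin} and decision making with partial observations \cite{jin}. A polynomial number of samples always determines the law approximately. The difficulty is computational, since a model with four states can encode a noisy parity \cite{mossel}.

Efficient algorithms therefore need an assumption. The classical results of Mossel and Roch \cite{mossel} and of Hsu, Kakade and Zhang \cite{hsu} require well conditioned emission \emph{and} transition matrices. Later work treats transitions of reduced rank \cite{siddiqi} and models with more states than symbols \cite{sharan,bhaskara}. These guarantees still depend on a smallest singular value of a moment matrix between a window of the past and a window of the future. This number can be arbitrarily small when a state is rare or when two states have nearly the same transitions.

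A weaker assumption is \emph{observability}: distinct distributions of the hidden state lead to distinct distributions of the next few symbols. It is the standard assumption in the theory of partially observable reinforcement learning \cite{jin,liu22,bstab}, where the algorithms use few samples but solve non-convex problems. Golowich, Moitra and Rohatgi \cite{gmr} showed that observable HMMs can be learned in quasipolynomial time. This leaves the question of whether observability alone is enough for polynomial time. We prove that it is.

\subsection{Comparisons with Related Work and Main Contributions}
The closest result is \cite{gmr}. It shows that the Bayes filter of an observable model forgets its initial condition, so that one may tabulate the next symbol as a function of a recent window. For one-step $\gamma$-observable models with $S$ states and $n$ symbols, this takes time $n^{O(\gamma^{-4}\log(ST/\varepsilon))}$. The bound is superpolynomial for constant $\gamma$ and exponential in $1/\gamma$. The same paper treats multi-step observability, again in quasipolynomial time. We know of no earlier polynomial-time algorithm, even for one-step observability with constant $\gamma$.

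Our method resembles that of Mao and Chen \cite{mao} for blind super-resolution, which builds on the vectorized Hankel lift \cite{vhl}. They lift the unknown to a low rank Hankel matrix, work with its factors, and confine the factors to a convex set of incoherent matrices on which the sampled operator is well behaved. Our algorithm acts similarly on the Hankel matrices of a random sequence, with two differences. Incoherence is measured in a metric that has to be learned. Moreover, the factor is exponentially large and is computed recursively, so projected gradient steps are replaced by one penalized projection of all factor columns along a history.

Several ideas are borrowed. Observable operators and predictive states come from \cite{jaeger,littman}, and their estimation by instrumental regression from \cite{hsu,hefny}. The stability bound in Lemma~\ref{lem:op} is of the type used in \cite{jin,liu22,bstab}. The determinant potential is standard for linear bandits \cite{abbasi}. If the learner may \emph{query} conditional distributions, all HMMs are learnable in polynomial time \cite{kakade,liumoitra}, and \cite{liumoitra} already uses convex projections to stop the growth of errors. Golowich, Liu and Shetty \cite{gls} combine a convex program along the generated sequence with a potential argument to learn models of low logit rank, also from queries. In our setting histories cannot be chosen, and a typical long history is never seen twice.

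This paper makes two contributions. The first is an algorithm, pathwise projection of Hankel factors (PP--HF), which learns every observable HMM in polynomial time from independent samples. Its guarantee covers all processes with a well conditioned predictive state and tolerates a small misspecification. The second is the step that replaces queries (Lemma~\ref{lem:key}). We continue a real history with symbols drawn from the current model and use the residual of the projection as an instrument. Either this instrument exposes a new direction of the Hankel factor, or the current model is provably accurate.

\subsection{Organization and Notation}
Section~\ref{sec:form} sets up the problem and Section~\ref{sec:alg} describes PP--HF. The guarantees are stated in Section~\ref{sec:main}, illustrated in Section~\ref{sec:ex} and proved in Section~\ref{sec:proof}. Section~\ref{sec:end} lists some remaining questions.

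Vectors and matrices are bold. We write $\norm{\cdot}$ for the Euclidean or spectral norm, $\fro{\cdot}$ for the Frobenius norm and $\sigma_k(\cdot)$ for the $k$-th largest singular value. The alphabet is $[n]=\{1,\dots,n\}$ with $n\ge2$, and $\ve_x$ is a standard basis vector. Semicolons denote vertical stacking and $\otimes$ is the Kronecker product. Strings are concatenated by juxtaposition, $y_{<t}=y_1\cdots y_{t-1}$, and $y_{\ge t}$ is the rest of $y$. For a law $P$ on strings, $P(h)$ is the probability of the prefix $h$. Total variation distance is $\TV$, and $c$ denotes absolute constants. Running time counts real arithmetic operations.

\section{Problem formulation}\label{sec:form}
An HMM consists of a Markov chain $s_1,s_2,\dots$ on $S$ states and symbols $y_t\in[n]$, where $y_t$ is drawn given $s_t$ independently of everything else. The transitions and the emissions may depend on $t$. Let $P$ be the law of $y_1\cdots y_{T'}$, and let $P_T$ be the law of the first $T\le T'$ symbols. The learner receives independent samples from $P$. It must output a law $Q$ on $[n]^T$, which can be sampled and evaluated in polynomial time, such that $\TV(P_T,Q)\le\varepsilon$. As in \cite{hsu,gmr}, $Q$ need not be an HMM.

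Define $\mO_t\in\R^{n^m\times S}$ by $\mO_t(u,s)=\Pr(y_t\cdots y_{t+m-1}=u\mid s_t=s)$. The model is \emph{$m$-step $\gamma$-observable}, where $0<\gamma\le1$, if
\begin{equation}\label{eq:obs}
\norm{\mO_t(\vb-\vb')}_1\ge\gamma\norm{\vb-\vb'}_1
\quad\text{for all distributions $\vb,\vb'$ on the states and all $t\le T$.}
\end{equation}

We work with a more general condition that does not mention hidden states. The \emph{Hankel matrix} of $P$ at time $t$ has a column for each history and a row for each future:
\[
\mZ_t(w,h)=P(hw),\qquad h\in[n]^{t-1},\quad w\in[n]^{T'-t+1}.
\]
Suppose that the learner can evaluate features of the future of the form
\begin{equation}\label{eq:feat}
\vf_t(w)=\big(\ve_{w_1};\vg_t(w)\big)\in\R^d,\qquad\norm{\vg_t(w)}\le1 .
\end{equation}
Thus $d\ge n$ and $\norm{\vf_t(w)}\le\sqrt2$. Let $\mF_t$ be the matrix with columns $\vf_t(w)$, and put
\[
\vq_t(h)=\mF_t\mZ_t\ve_h=\E_P\big[\mathbf 1\{y_{<t}=h\}\,\vf_t(y_{\ge t})\big].
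\]
The first $n$ entries of $\vq_t(h)$ are the probabilities $P(hx)$, $x\in[n]$. For the empty history we write $\vq_1$.

\begin{assumption}\label{ass}
For a known $\kappa\ge1$, all $1\le t\le T$ and all real vectors $\bal$,
\[
\norm{\mZ_t\bal}_1\le\kappa\norm{\mF_t\mZ_t\bal}.
\]
\end{assumption}
\begin{remark}
Assumption~\ref{ass} depends only on the column space of $\mZ_t$. It puts no lower bound on any singular value of $\mZ_t$, and it provides no features of the past. We verify it for observable HMMs in Section~\ref{sec:cor}.
\end{remark}

Under Assumption~\ref{ass}, $\mZ_t$ has rank at most $d$, and the vectors $\vq_t(h)$ are the columns of its right factor. These columns obey a stable linear recursion, whose proof is in Section~\ref{sec:aux}.

\begin{lemma}\label{lem:op}
Under Assumption~\ref{ass} there are matrices $\mB_{t,x}\in\R^{d\times d}$, for $1\le t<T$ and $x\in[n]$, such that
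\begin{equation}\label{eq:rec}
\vq_{t+1}(hx)=\mB_{t,x}\vq_t(h).
\end{equation}
The stacked matrix $\mB_t=(\mB_{t,1};\dots;\mB_{t,n})$ satisfies $\norm{\mB_t}\le2\kappa$. Moreover, for $1\le s\le t\le T$,
\begin{equation}\label{eq:stab}
\sum_{y_s,\dots,y_{t-1}}\norm{\mB_{t-1,y_{t-1}}\cdots\mB_{s,y_s}}\le2\kappa d,
\end{equation}
where an empty product is the identity.
\end{lemma}

\section{Algorithm: pathwise projection}\label{sec:alg}
Call a random vector $\bphi$ an \emph{instrument} at time $t$ if it is independent of $y_{\ge t}$ given $y_{<t}$. Its moments are
\begin{equation}\label{eq:XY}
\mX=\E\big[\vf_t(y_{\ge t})\,\bphi^\tran\big],\qquad
\mY=\E\big[\big(\ve_{y_t}\otimes\vf_{t+1}(y_{\ge t+1})\big)\,\bphi^\tran\big].
\end{equation}
With $\overline\bphi(h)=\E[\bphi\mid y_{<t}=h]$, we have $\mX=\sum_h\vq_t(h)\overline\bphi(h)^\tran$, and the $x$-th block of $\mY$ is $\sum_h\vq_{t+1}(hx)\overline\bphi(h)^\tran$. Hence \eqref{eq:rec} gives
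\begin{equation}\label{eq:iv}
\mY=\mB_t\mX .
\end{equation}
Ridge regression on estimates of such moments produces a matrix $\hB_t$ and a Gram matrix $\bL_t\succ0$. We will show that $\|(\hB_t-\mB_t)\vz\|\le\delta\|\bL_t^{-1/2}\vz\|$ for a small $\delta$. So $\hB_t$ is reliable on \emph{incoherent} vectors, those with moderate $\|\bL_t^{-1/2}\vz\|$, and we know little about it elsewhere.

One could iterate $\hB_{t,x}$ and project onto an incoherent set after each symbol. However, the Euclidean projection need not be non-expansive in the norm that the true recursion contracts, and the resulting error bound is exponential in $T$. We therefore treat all steps together.

\paragraph{The model.}
Fix $\delta>0$, $\mu\in(0,1)$, an estimate $\hp$ of $\vq_1$, and matrices $\hB_t$ and $\bL_t\succ0$ for $t<T$. They define a law $Q$ by induction on $t\le T$. Let $h=y_{<t}$, and suppose that the positive numbers $r_s=Q(y_s\mid y_{<s})$, $s<t$, are already defined. A trajectory $\vz=(\vz_1,\dots,\vz_t)$ of vectors in $\R^d$ has the residuals
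\begin{equation}\label{eq:res}
\bxi_0=\frac{\vz_1-\hp}{\delta},\qquad
\bxi_s=\frac{r_s\vz_{s+1}-\hB_{s,y_s}\vz_s}{\delta},\qquad
\bze_s=\bL_s^{-1/2}\vz_s\qquad(1\le s<t).
\end{equation}
The \emph{pathwise projection} at $h$ is the least squares problem
\begin{equation}\label{eq:J}
J(h)=\min_{\vz}\Big\{\sum_{s=0}^{t-1}\norm{\bxi_s}^2+\sum_{s=1}^{t-1}\norm{\bze_s}^2\Big\}.
\end{equation}
Its minimizer $\hz$ is unique because $r_s>0$. We denote the residuals of $\hz$ by $\hxi_s$ and $\hze_s$. Let $\va$ consist of the positive parts of the first $n$ entries of $\hz_t$, and set
\begin{equation}\label{eq:Q}
Q(x\mid h)=(1-\mu)\frac{\va(x)}{\norm{\va}_1}+\frac{\mu}{n},
\end{equation}
where the fraction is read as $1/n$ if $\va=\bm0$. In particular $Q$ has full support. Note that the whole trajectory is recomputed when $h$ is extended.

\paragraph{The instruments.}
For a history $y\in[n]^{T-1}$ and $1\le t<T$, take the residuals of \eqref{eq:J} at $y$ and put
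\begin{equation}\label{eq:phi}
\bphi_t(y)=J(y)^{-1/2}\big(\hze_t;\ \ve_{y_t}\otimes\hxi_t\big)\in\R^{(n+1)d},
\end{equation}
with $\bphi_t(y)=\bm0$ if $J(y)=0$. Then $\norm{\bphi_t(y)}\le1$. This vector depends on symbols after time $t-1$, so we do not evaluate it on the real sample. We keep the real history $y_{<t}$, draw a continuation $y'=y'_t\cdots y'_{T-1}$ from $Q(\cdot\mid y_{<t})$, and use $\bphi_t(y_{<t}y')$. This is an instrument at time $t$. Its moments \eqref{eq:XY} are denoted by $\mX_t$ and $\mY_t$.

For accuracy $\varepsilon$ and failure probability $\beta$, both in $(0,1)$, the parameters are
\begin{equation}\label{eq:par}
\begin{gathered}
\delta=\frac{\varepsilon^2}{288\,\kappa(dn)^{3/2}T^{5/2}},\qquad
\lambda=\frac{\delta^2}{25\kappa^2},\qquad
\mu=\frac{\varepsilon}{6T},\\
K=\Big\lceil8dT\log_2\frac{dT}{\lambda}\Big\rceil,\qquad
\eta=\sqrt{\frac\lambda K},\qquad
N=\Big\lceil\frac{48}{\eta^2}\log\frac{2KT}{\beta}\Big\rceil .
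\end{gathered}
\end{equation}

\begin{algorithm}[h]
\caption{PP--HF}\label{alg}
\begin{algorithmic}
\State Input: features $\vf_t$, parameters \eqref{eq:par}, independent sample sequences
\State Initialization: $\hp=$ the mean of $\vf_1$ over $N$ sequences
\For{$k=1,2,\dots$}
\State $\bL_t=\lambda\mI+\sum_{j<k}\hX_t^{(j)}\big(\hX_t^{(j)}\big)^\tran$ and
$\hB_t=\sum_{j<k}\hY_t^{(j)}\big(\hX_t^{(j)}\big)^\tran\bL_t^{-1}$, for $1\le t<T$
\State Define $Q$ by \eqref{eq:res}--\eqref{eq:Q} and the instruments by \eqref{eq:phi}
\State $\hX_t^{(k)},\hY_t^{(k)}=$ the empirical versions of $\mX_t,\mY_t$ over $N$ new sequences, for $1\le t<T$
\State \textbf{if} $\sum_{t<T}\big\|\bL_t^{-1/2}\hX_t^{(k)}\big\|_{\mathsf F}^2\le1$ \textbf{then return} $Q$
\EndFor
\end{algorithmic}
\end{algorithm}

Problem \eqref{eq:J} has the form of a fixed-interval smoother \cite{rts}. Its normal equations are block tridiagonal and can be solved in $O(d^3T)$ operations. Drawing a string from $Q$, or evaluating $Q$ on a string, therefore costs $O(d^3T^2)$. Each sample sequence needs fewer than $T$ continuations and $2T$ outer products. Apart from the evaluation of the features, the algorithm thus spends $O(d^4T^3)$ operations per sample.

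\section{Main result}\label{sec:main}
\begin{theorem}\label{thm}
Let $P$ satisfy Assumption~\ref{ass}. Run Algorithm~\ref{alg} on independent samples from $P$, or from any law $P'$ with $\TV(P,P')\le\eta/6$. The algorithm stops within $K$ rounds and uses at most
\[
N(K+1)=O\Big(\frac{\kappa^4d^5n^3T^7}{\varepsilon^4}\log^3\frac{\kappa dT}{\varepsilon\beta}\Big)
\]
sequences, with $O(d^4T^3)$ operations and $T$ feature evaluations for each. With probability at least $1-\beta$ its output satisfies
\[
\TV(P_T,Q)\le\varepsilon .
\]
\end{theorem}

For HMMs we obtain the following consequence. In part (b), $\mO_t^{\rm lin}\in\R^{mn\times S}$ is the matrix whose $s$-th column is $\E[(\ve_{y_t};\dots;\ve_{y_{t+m-1}})\mid s_t=s]$.

\begin{corollary}\label{cor}
Consider an HMM with an arbitrary initial distribution and time-dependent transitions and emissions. Let $m$ and $\gamma\in(0,1]$ be given. From independent sequences of length $T+m-1$, the law $P_T$ can be learned to total variation error $\varepsilon$, with probability at least $1-\beta$, in time
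\begin{itemize}
\item[(a)] $\poly(n^m,T,1/\gamma,1/\varepsilon,\log(1/\beta))$, if the model is $m$-step $\gamma$-observable;
\item[(b)] $\poly(n,m,T,1/\gamma,1/\varepsilon,\log(1/\beta))$, if $\sigma_S(\mO_t^{\rm lin})\ge\gamma$ for all $t\le T$;
\item[(c)] $\poly(S,n,m,T,1/\gamma,1/\varepsilon,\log(1/\beta))$, if $S$ is given and $\sigma_S(\mO_t)\ge\gamma$ for all $t\le T$.
\end{itemize}
\end{corollary}

\begin{remark}
Part (a) replaces the quasipolynomial time of \cite{gmr} by polynomial time, and makes the dependence on $1/\gamma$ polynomial as well. With $m=1$, part (c) is the guarantee of \cite{hsu} for the joint law, up to the exponents, with no dependence on the conditioning of the transitions or on the probabilities of the states. For general $m$ its hypothesis is the weakly revealing condition of \cite{liu22} in the absence of actions.
\end{remark}
\begin{remark}
The features in part (b) are, up to scaling, the columns of the vectorized Hankel lift \cite{vhl,mao} of the matrix $[\ve_{y_1},\ve_{y_2},\dots]$. For a time-invariant model, $\mO_t^{\rm lin}$ is the observability matrix of linear systems theory. Such lifts were used in \cite{andersson} to estimate linear predictors of an HMM. Here they yield its full law, and the window may be polynomially long.
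\end{remark}
\begin{remark}
It is also shown in \cite{gmr} that \emph{planning} in observable models with actions needs quasipolynomial time under the exponential time hypothesis. Corollary~\ref{cor} shows that learning an HMM does not share this barrier.
\end{remark}
\begin{remark}
The exponents in Theorem~\ref{thm} are large and we have not optimized them. The theorem settles polynomial-time learnability. It does not determine the optimal sample size.
\end{remark}

\section{Examples}\label{sec:ex}
We report no numerical experiments. The examples below indicate the scope of the result and are not used in the proofs.

\subsection{A process that recent windows cannot track}
Fix an unknown $a\in\{0,1\}^T$ with $a_1=1$, and use the alphabet $\{0,1,+,-,\#\}$. While the process is running, it emits a uniform bit with probability $1-1/T$. Otherwise it emits the sign of $(-1)^{\sum_{i<t}a_iy_i}$, stops, and emits $\#$ from then on. This is an HMM with a constant number of states.

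Given a history, the future has one of three laws, according to whether the process is running with even parity, running with odd parity, or stopped. In a combination of these laws with coefficients $c_+,c_-,c_\#$, the next symbols $+,-,\#$ receive the weights $c_+/T$, $c_-/T$, $c_\#$. So Assumption~\ref{ass} holds with $d=5$ and $\kappa=\sqrt3\,T$. On the other hand, the parity of a running process is independent of every window that omits $y_1$. Moment matrices built from such windows miss one direction of the Hankel factor, and a predictor based on them can only guess the sign. A table over all longer windows has size $2^{\Omega(T)}$.

\subsection{The dependence on $m$ and $\gamma$}
For $m=T$, every law on $[n]^T$ is the output of an $m$-step $1$-observable HMM, whose state is the remaining string. The bound in Corollary~\ref{cor}(a) does not involve $S$, so it must be exponential in $m$.

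Next, take the noisy parity model of \cite{mossel}, and let each state announce itself by a new symbol with probability $\gamma=2^{-T}$. The new model is one-step $\gamma$-observable and lies within $T2^{-T}$ of the old one in total variation. An algorithm with time polynomial in $\log(1/\gamma)$ would therefore learn noisy parities in polynomial time.

\section{Proof of Theorem \ref{thm}}\label{sec:proof}
Call the parameters $(\hp,\hB_t,\bL_t)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\norm{\hp-\vq_1}\le\delta\qquad\text{and}\qquad
\norm{\bD_t}\le1\ \text{ for all }t<T,\quad\text{where }\ \bD_t=\delta^{-1}(\mB_t-\hB_t)\bL_t^{1/2}.
\end{equation}
We write $\bD_{t,x}$ for the $x$-th block of $\bD_t$. Admissibility says nothing about the amount that has been learned. For instance, $\hB_t=\bm0$ and $\bL_t=\lambda\mI$ satisfy the second condition. Progress is measured by the cost $J$.

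The theorem rests on three lemmas, which are proved in Sections~\ref{sec:p1}--\ref{sec:p3}. The first concerns the loop. The second converts the stopping rule into a bound on the cost, and the third converts a bound on the cost into accuracy.

\begin{lemma}\label{lem:loop}
Algorithm~\ref{alg} stops within $K$ rounds. With probability at least $1-\beta$, the parameters of its last round are admissible and the exact moments of that round satisfy
$\sum_{t<T}\|\bL_t^{-1/2}\mX_t\|_{\mathsf F}\le2\sqrt T$.
\end{lemma}

\begin{lemma}\label{lem:key}
For admissible parameters,
\[
\E_{y\sim Q}\sqrt{J(y_{<T})}\le1+\sqrt{2d}\,\sum_{t<T}\fro{\bL_t^{-1/2}\mX_t}.
\]
\end{lemma}

\begin{lemma}\label{lem:acc}
For admissible parameters and every $R\ge1$,
\[
\TV(P_T,Q)\le Q\big(J(y_{<T})>R^2\big)+8\kappa dn^{3/2}T^2\delta R+2\mu T .
\]
\end{lemma}

On the event of Lemma~\ref{lem:loop}, Lemma~\ref{lem:key} gives
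$\E_Q\sqrt{J}\le1+2\sqrt{2dT}\le4\sqrt{dT}$.
Choose $R=12\sqrt{dT}/\varepsilon$ in Lemma~\ref{lem:acc}. The first term is at most $\varepsilon/3$ by Markov's inequality, and each of the other two equals $\varepsilon/3$ by \eqref{eq:par}. This proves the error bound. The sample bound follows from \eqref{eq:par} and $n\le d$, and the cost per sample was computed in Section~\ref{sec:alg}. \qed

\subsection{Proof of Lemma \ref{lem:loop}}\label{sec:p1}
\paragraph{Bounding the number of rounds.}
For any matrix $\mM$ we have $\det(\mI+\mM\mM^\tran)\ge1+\fro{\mM}^2$. If the algorithm does not stop in round $k$, then the update multiplies $\prod_{t<T}\det\bL_t$ by at least
\[
\prod_{t<T}\Big(1+\big\|\bL_t^{-1/2}\hX_t^{(k)}\big\|_{\mathsf F}^2\Big)>2 .
\]
Each $\hX_t^{(k)}$ has Frobenius norm at most $\sqrt2$. After $K$ rounds without stopping we would therefore have
\[
2^K\le\prod_{t<T}\det(\bL_t/\lambda)\le(1+2K/\lambda)^{dT}.
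\]
Put $A=dT/\lambda\ge2$. Then $K\le9dT\log_2A\le9dTA$, so $1+2K/\lambda\le3K/\lambda\le27A^2\le A^7$. This gives $K\le7dT\log_2A$, contrary to the definition of $K$.

\paragraph{Bounding the sampling errors.}
Condition on all rounds before round $k$. Each of $\hX_t^{(k)}$ and $\hY_t^{(k)}$ is then a mean of $N$ independent, identically distributed matrices of Frobenius norm at most $\sqrt2$. The same holds for $\hp$. Sampling from $P'$ instead of $P$ changes each expectation by at most $2\sqrt2\,\TV(P,P')\le\eta/2$.

There are at most $2KT$ such means. Apply Lemma~\ref{lem:hoef} to each with $\beta'=\beta/(2KT)$. Since $\log(1/\beta')\ge1$, the deviation from the expectation is at most $\sqrt{12\log(1/\beta')/N}\le\eta/2$. Thus, with probability at least $1-\beta$, in every round and for every $t<T$,
\begin{equation}\label{eq:event}
\norm{\hp-\vq_1}\le\eta,\qquad
\big\|\hX_t^{(k)}-\mX_t\big\|_{\mathsf F}\le\eta,\qquad
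\big\|\hY_t^{(k)}-\mY_t\big\|_{\mathsf F}\le\eta,
\end{equation}
where $\mX_t,\mY_t$ are the moments under $P$ of the instrument of round $k$. We assume \eqref{eq:event} from now on.

\paragraph{Verifying admissibility.}
Clearly $\eta\le\delta$. Fix $t$. Let $\hX$ and $\hY$ be the horizontal concatenations of $\hX_t^{(j)}$ and $\hY_t^{(j)}$ over the rounds before the last one. By \eqref{eq:iv}, \eqref{eq:event} and $\norm{\mB_t}\le2\kappa$, each block of $\hY-\mB_t\hX$ has Frobenius norm at most $3\kappa\eta$. Hence $\|\hY-\mB_t\hX\|\le3\kappa\eta\sqrt K=3\kappa\sqrt\lambda$. From $\bL_t=\lambda\mI+\hX\hX^\tran$ and $\hB_t=\hY\hX^\tran\bL_t^{-1}$ we get
\[
(\hB_t-\mB_t)\bL_t^{1/2}=(\hY-\mB_t\hX)\,\hX^\tran\bL_t^{-1/2}-\lambda\mB_t\bL_t^{-1/2}.
\]
Here $\|\hX^\tran\bL_t^{-1/2}\|\le1$ and $\|\bL_t^{-1/2}\|\le\lambda^{-1/2}$. The right side thus has norm at most $5\kappa\sqrt\lambda=\delta$, which proves \eqref{eq:adm}.

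Finally, in the last round $k$, the stopping rule, the Cauchy--Schwarz inequality and \eqref{eq:event} give
\[
\sum_{t<T}\fro{\bL_t^{-1/2}\mX_t}
\le\sum_{t<T}\big\|\bL_t^{-1/2}\hX_t^{(k)}\big\|_{\mathsf F}+\frac{T\eta}{\sqrt\lambda}
\le\sqrt T+\frac{T}{\sqrt K}\le2\sqrt T. \tag*{\qed}
\]

\subsection{Proof of Lemma \ref{lem:key}}\label{sec:p2}
Fix $y\in[n]^{T-1}$. We compare the minimizer of \eqref{eq:J} with the true factor columns, normalized by the probabilities of the \emph{model}:
\[
\vz_t^\natural=\frac{\vq_t(y_{<t})}{Q(y_{<t})},\qquad1\le t\le T .
\]
By \eqref{eq:rec} and $Q(y_{<t+1})=r_tQ(y_{<t})$, we have $r_t\vz_{t+1}^\natural=\mB_{t,y_t}\vz_t^\natural$. The residuals \eqref{eq:res} of this trajectory are therefore
\[
\bxi_0^\natural=\frac{\vq_1-\hp}{\delta},\qquad
\bze_t^\natural=\bL_t^{-1/2}\vz_t^\natural,\qquad
\bxi_t^\natural=\frac{(\mB_{t,y_t}-\hB_{t,y_t})\vz_t^\natural}{\delta}=\bD_{t,y_t}\bze_t^\natural .
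\]
The residual vector is an affine function of the trajectory. Its value at the minimizer is thus orthogonal to the difference between any two of its values. Consequently
\[
J(y)=\ip{\hxi_0,\bxi_0^\natural}+\sum_{t=1}^{T-1}\Big(\ip{\hze_t,\bze_t^\natural}+\ip{\hxi_t,\bxi_t^\natural}\Big)
=\ip{\hxi_0,\bxi_0^\natural}+\sum_{t=1}^{T-1}\ip{\hze_t+\bD_{t,y_t}^\tran\hxi_t,\ \bze_t^\natural}.
\]
Let $\mN_t=[\,\mI_d\ \ \bD_t^\tran\,]\in\R^{d\times(n+1)d}$. This matrix does not depend on $y$. Since $\bD_t$ has $d$ columns and norm at most one, $\fro{\mN_t}^2\le2d$. By \eqref{eq:phi},
\[
\hze_t+\bD_{t,y_t}^\tran\hxi_t=\sqrt{J(y)}\;\mN_t\bphi_t(y).
\]
Also $\|\hxi_0\|\le\sqrt{J(y)}$ and $\|\bxi_0^\natural\|\le1$. Dividing by $\sqrt{J(y)}$ yields
\begin{equation}\label{eq:point}
\sqrt{J(y)}\le1+\sum_{t=1}^{T-1}\frac{1}{Q(y_{<t})}\ip{\mN_t\bphi_t(y),\ \bL_t^{-1/2}\vq_t(y_{<t})}.
\end{equation}
If $J(y)=0$, then $\bphi_t(y)=\bm0$ and \eqref{eq:point} holds as well.

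Now average over $y\sim Q$. Put $\overline\bphi_t(h)=\E_Q[\bphi_t(y)\mid y_{<t}=h]$. This is the conditional mean of the instrument in Section~\ref{sec:alg}, because its continuation is drawn from $Q$. Hence $\mX_t=\sum_h\vq_t(h)\overline\bphi_t(h)^\tran$. In the $t$-th term of \eqref{eq:point}, the probability $Q(h)>0$ of the history cancels the denominator. The mean of that term is exactly
\[
\sum_{h\in[n]^{t-1}}\ip{\mN_t\overline\bphi_t(h),\ \bL_t^{-1/2}\vq_t(h)}
=\tr\big(\mN_t^\tran\bL_t^{-1/2}\mX_t\big)
\le\sqrt{2d}\,\fro{\bL_t^{-1/2}\mX_t}.
\]
Summing over $t$ proves the lemma. Note that no closeness of $Q$ to $P$ was used. \qed

\subsection{Proof of Lemma \ref{lem:acc}}\label{sec:p3}
Let $\mathcal G_t=\{h\in[n]^{t-1}:J(h)\le R^2\}$. Deleting the last vector of a trajectory only removes nonnegative terms from \eqref{eq:J}. So $J$ does not decrease when a history is extended, and $hx\in\mathcal G_{t+1}$ implies $h\in\mathcal G_t$.

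\paragraph{Bounding the error of the factor.}
Fix $h=y_{<t}\in\mathcal G_t$, let $\hz$ be the minimizer at $h$, and put $\hq_s=Q(y_{<s})\hz_s$ for $s\le t$. By \eqref{eq:res} and the definition of $\bD_s$,
\[
\hq_{s+1}=Q(y_{<s})\big(\hB_{s,y_s}\hz_s+\delta\hxi_s\big)
=\mB_{s,y_s}\hq_s+\delta\,Q(y_{<s})\big(\hxi_s-\bD_{s,y_s}\hze_s\big).
\]
Every residual has norm at most $R$. The last term therefore has norm at most $2\delta R\,Q(y_{<s})$. Likewise $\norm{\hq_1-\vq_1}\le\delta R+\delta\le2\delta R$. Subtract \eqref{eq:rec} and unroll the recursion. Writing $\hq_t(h)$ for $\hq_t$, we obtain
\[
\norm{\hq_t(h)-\vq_t(h)}\le2\delta R\Big(\norm{\mB_{t-1,y_{t-1}}\cdots\mB_{1,y_1}}
+\sum_{s=1}^{t-1}Q(y_{<s})\norm{\mB_{t-1,y_{t-1}}\cdots\mB_{s+1,y_{s+1}}}\Big).
\]
The residuals depend on all of $h$, but they no longer appear on the right side, which involves only the true operators. We sum the right side over all $h\in[n]^{t-1}$. In the $s$-th summand, the sum over $y_{<s}$ gives $1$, the sum over $y_s$ gives $n$, and the remaining sum is bounded by \eqref{eq:stab}. Therefore
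\begin{equation}\label{eq:fac}
\sum_{h\in\mathcal G_t}\norm{\hq_t(h)-\vq_t(h)}\le2\delta R\cdot2\kappa d\,\big(1+n(t-1)\big)\le4\kappa dnT\delta R .
\end{equation}

\paragraph{Bounding the error of one prediction.}
Let $\va$ consist of the positive parts of the first $n$ entries of $\hq_t(h)$. It is a positive multiple of the vector used in \eqref{eq:Q}. Let $\vb=(P(hx))_{x\in[n]}$ be the first $n$ entries of $\vq_t(h)$. Since $\vb\ge\bm0$, we have $\norm{\va-\vb}_1\le\sqrt n\,\norm{\hq_t(h)-\vq_t(h)}$. Since $\norm{\vb}_1=P(h)$,
\[
\Big\|P(h)\frac{\va}{\norm{\va}_1}-\vb\Big\|_1\le\big|\norm{\vb}_1-\norm{\va}_1\big|+\norm{\va-\vb}_1\le2\norm{\va-\vb}_1 .
\]
If $\va=\bm0$, the left side is at most $2\norm{\vb}_1$, which is the same bound. Mixing with the uniform law adds at most $2\mu P(h)$. Hence
\begin{equation}\label{eq:one}
\sum_{x}\big|P(h)Q(x\mid h)-P(hx)\big|\le2\sqrt n\,\norm{\hq_t(h)-\vq_t(h)}+2\mu P(h).
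\end{equation}

\paragraph{Summing over time.}
Put $D_0=0$ and $D_t=\sum_{h\in\mathcal G_t}\sum_x|Q(hx)-P(hx)|$. We have
\[
|Q(hx)-P(hx)|\le|Q(h)-P(h)|\,Q(x\mid h)+|P(h)Q(x\mid h)-P(hx)|.
\]
Summed over $h\in\mathcal G_t$ and $x$, the first term is at most $D_{t-1}$. Indeed it vanishes for $t=1$, and for $t>1$ every $h\in\mathcal G_t$ extends a history in $\mathcal G_{t-1}$. The second term is controlled by \eqref{eq:one} and \eqref{eq:fac}. This gives
\[
D_t\le D_{t-1}+8\kappa dn^{3/2}T\delta R+2\mu .
\]
Finally,
\[
\TV(P_T,Q)=\sum_{y\in[n]^T}\max\{Q(y)-P(y),0\}\le Q(y_{<T}\notin\mathcal G_T)+D_T,
\]
and the lemma follows. \qed

\subsection{Proof of Corollary \ref{cor}}\label{sec:cor}
Take $T'=T+m-1$. Given $\bal$, define $\vv\in\R^S$ by $\vv(s)=\sum_h\bal(h)\Pr(y_{<t}=h,\ s_t=s)$. By the Markov property,
\[
(\mZ_t\bal)(w)=\sum_s\vv(s)\Pr(y_{\ge t}=w\mid s_t=s),\qquad\text{so}\qquad\norm{\mZ_t\bal}_1\le\norm{\vv}_1 .
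\]
Let $\mG_t$ have the columns $\E[\vg_t\mid s_t=s]$. Then $\mG_t\vv$ is a subvector of $\mF_t\mZ_t\bal$. Assumption~\ref{ass} thus holds as soon as $\norm{\vv}_1\le\kappa\norm{\mG_t\vv}$ for all $\vv$ and $t\le T$. In each case we choose $\vg_t$ to ensure this and apply Theorem~\ref{thm}.

\paragraph{Part (a).}
Let $\vg_t\in\R^{n^m}$ be the indicator vector of the next $m$ symbols, so that $\mG_t=\mO_t$. Let $\theta$ be the sum of the entries of $\vv$, and let $\vb$ be any distribution on the states. The columns of $\mO_t$ are distributions, so $|\theta|\le\norm{\mO_t\vv}_1$. The vector $\vv-\theta\vb$ has sum zero and is a multiple of a difference of two distributions. By \eqref{eq:obs},
\[
\norm{\vv}_1\le|\theta|+\gamma^{-1}\big(\norm{\mO_t\vv}_1+|\theta|\big)\le3\gamma^{-1}\norm{\mO_t\vv}_1\le3\gamma^{-1}n^{m/2}\norm{\mO_t\vv}.
\]
We may take $d=n+n^m$ and $\kappa=3n^{m/2}/\gamma$.

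\paragraph{Part (b).}
Let $\vg_t=m^{-1/2}(\ve_{y_t};\dots;\ve_{y_{t+m-1}})$, so that $\mG_t=m^{-1/2}\mO_t^{\rm lin}$. The hypothesis forces $S\le mn$. Hence
$\norm{\vv}_1\le\sqrt S\norm{\vv}\le\gamma^{-1}\sqrt{Sm}\,\norm{\mG_t\vv}$,
and we may take $d=(m+1)n$ and $\kappa=m\sqrt n/\gamma$.

\paragraph{Part (c).}
Let $\bm\Pi\in\R^{\ell\times n^m}$ have independent uniform entries $\pm\ell^{-1/2}$, with $\ell=\lceil c(S+\log(4T/\beta))\rceil$. Let $\vg_t$ be the column of $\bm\Pi$ indexed by the next $m$ symbols. Then $\norm{\vg_t}=1$ and $\mG_t=\bm\Pi\mO_t$. A column is generated only when it is first needed, so the running time stays polynomial. By Lemma~\ref{lem:jl} and a union bound, with probability at least $1-\beta/2$ we have $\norm{\bm\Pi\mO_t\vv}\ge\norm{\mO_t\vv}/2\ge\gamma\norm{\vv}/2$ for all $\vv$ and $t\le T$. We take $d=n+\ell$ and $\kappa=2\sqrt S/\gamma$, and apply the theorem with failure probability $\beta/2$. \qed

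\subsection{Auxiliary Lemmas}\label{sec:aux}
\begin{proof}[Proof of Lemma~\ref{lem:op}]
By Assumption~\ref{ass}, the rule $\mF_t\mZ_t\bal\mapsto\mZ_t\bal$ defines a linear map on $\range(\mF_t\mZ_t)$. Let $\mM_t$ be this map composed with the orthogonal projection of $\R^d$ onto that range. Then
\[
\norm{\mM_t\vv}_1\le\kappa\norm{\vv},\qquad\range(\mM_t)\subseteq\range(\mZ_t),\qquad\mM_t\mF_t\mZ_t=\mZ_t .
\]
For a vector $\bm u$ indexed by futures, define $(\mR_x\bm u)(w)=\bm u(xw)$. The Hankel structure gives $\mR_x\mZ_t\ve_h=\mZ_{t+1}\ve_{hx}$. Put $\mB_{t,x}=\mF_{t+1}\mR_x\mM_t$. Then
\[
\mB_{t,x}\vq_t(h)=\mF_{t+1}\mR_x\mZ_t\ve_h=\vq_{t+1}(hx),
\]
which is \eqref{eq:rec}. Moreover $\mR_x$ maps $\range(\mZ_t)$ into $\range(\mZ_{t+1})$, on which $\mM_{t+1}\mF_{t+1}$ is the identity. For $s<t$ it follows that
\[
\mB_{t-1,y_{t-1}}\cdots\mB_{s,y_s}=\mF_t\mR_{y_{t-1}}\cdots\mR_{y_s}\mM_s .
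\]
As $y_s,\dots,y_{t-1}$ vary, the vectors $\mR_{y_{t-1}}\cdots\mR_{y_s}\mM_s\vv$ partition the entries of $\mM_s\vv$. Since $\norm{\mF_t\bm u}\le\sqrt2\norm{\bm u}_1$,
\[
\sum_{y_s,\dots,y_{t-1}}\norm{\mB_{t-1,y_{t-1}}\cdots\mB_{s,y_s}\vv}\le\sqrt2\,\norm{\mM_s\vv}_1\le2\kappa\norm{\vv}.
\]
The case $t=s+1$ gives $\norm{\mB_s}\le2\kappa$. The spectral norm of a matrix is at most the sum of the norms of its columns, so summing over $\vv=\ve_1,\dots,\ve_d$ gives \eqref{eq:stab}. For $s=t$ that bound is trivial.
\end{proof}

\begin{lemma}\label{lem:hoef}
Let $\overline{\bm u}$ be the mean of $N$ independent, identically distributed random vectors of Euclidean norm at most $\sqrt2$. With probability at least $1-\beta'$,
\[
\norm{\overline{\bm u}-\E\overline{\bm u}}\le\sqrt{2/N}\,\big(1+\sqrt{2\log(1/\beta')}\big).
\]
\end{lemma}
\begin{proof}
The left side has expectation at most $\sqrt{2/N}$, by its second moment. Changing one vector changes it by at most $2\sqrt2/N$. By the bounded differences inequality \cite{mcdiarmid}, it exceeds its expectation by $u$ with probability at most $\exp(-Nu^2/4)$.
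\end{proof}

\begin{lemma}[special case of {\cite[Theorem 4.6.1]{vershynin}}]\label{lem:jl}
Let $\bm\Pi$ have $\ell$ rows and independent uniform entries $\pm\ell^{-1/2}$, and let $V$ be a fixed subspace of dimension $S$. If $\ell\ge c(S+\log(2/\beta'))$, then with probability at least $1-\beta'$ we have $\norm{\bm\Pi\bm u}\ge\norm{\bm u}/2$ for all $\bm u\in V$.
\end{lemma}

\section{Conclusion}\label{sec:end}
Observability alone makes hidden Markov models learnable in polynomial time from independent samples. The algorithm works with one factor of the Hankel matrix, keeps it incoherent along each history, and finds the directions that it still has to learn from its own residuals. It remains to determine the best sample size achievable in polynomial time, and whether the output can be required to be an HMM. It would also be interesting to treat systems with actions, where the method might reduce learning to planning in a known model.

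\end{document}
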